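\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Steiner systems with a prescribed automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2\le t<k$ and a finite group $G$, we find the divisibility conditions for a $G$-invariant Steiner system $S(t,k,v)$. They are necessary and sufficient for every large $G$-set whose fixed point sets have suitable orders of magnitude, and $G$ can then be made the full automorphism group. In particular, if no prime less than $t$ divides $|G|$, then $G$ is the automorphism group of an $S(t,k,v)$ for all large admissible $v$. The case $t=2$ contains a conjecture of Babai.
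\end{abstract}

\maketitle

\section{Introduction}

In his 1981 survey, Babai \cite[Problem~2.7, Conjecture~2.8]{Ba} asked whether, for each $k\ge3$, every finite group $G$ acts faithfully on a $2$-$(v,k,1)$-design. He conjectured that $G$ is even the full automorphism group of one.

Mendelsohn \cite{Me} had proved this for triple systems, and also for quadruple systems. It is known when $k$ or $k-1$ is a prime power \cite{Ba,Ka1}. For triple systems, Doyen and Kantor \cite{DK} obtained all large admissible orders, and Cameron \cite{Ca} completed partial systems so that their automorphisms extend. For general $k$ the results concern subgroups. Wilson and Lamken--Wilson treated groups whose order divides $k$ or $k-1$ (see \cite{Ba,LW}). Kantor \cite{Ka2} treated all groups of odd order, for all large admissible $v$, as well as some groups of even order.

These are instances of one question: \emph{when is there a Steiner system $S(t,k,v)$ invariant under a given group action?} For the trivial group and large $v$, Wilson \cite{Wi2} ($t=2$) and Keevash \cite{Ke1} showed that it suffices for $v$ to be \emph{admissible}, meaning that the numbers $\lambda_i:=\binom{v-i}{t-i}/\binom{k-i}{t-i}$, $0\le i\le t$, are integers. We prove an equivariant version of this theorem for all $t$, $k$ and $G$.

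Throughout, $2\le t<k$ and $G$ is a finite group. Let $Y$ be a $G$-set with exactly one orbit of each isomorphism type. A \emph{profile} is a function $r\colon Y\to\Z$, and $|r|:=\sum_y r(y)$. If $r\ge0$, its stabilizer $G_r$ acts through the first coordinate on
\[
X_r:=\{(y,j)\mid y\in Y,\ 1\le j\le r(y)\}.
\]
Every finite $G$-set is isomorphic to $X_n$ for a unique $G$-invariant $n\ge0$, called its profile. For any profile $r$ and any $L\le G_r$, let $E_{L,s}(r)$ be the part of degree $s$ of
\[
\prod_O(1+x_O)^{r(O)} .
\]
Here $O$ runs through the $L$-orbits on $Y$, the variable $x_O$ has degree $|O|$, and $r(O)$ is the common value of $r$ on $O$. If $r\ge0$, this polynomial enumerates the $L$-invariant $s$-subsets of $X_r$.

Call a $G$-invariant profile $n$ \emph{divisible} if, for each profile $u\ge0$ with $i:=|u|<t$, there is a finite $G_u$-set $\mathcal R$ whose members $\rho$ are equivariantly assigned signs $\eps_\rho=\pm1$ and profiles $r_\rho\ge0$ with $|r_\rho|=k-i$, such that
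\begin{equation}\label{div}
E_{L,t-i}(n-u)=\sum_{\rho\in\mathcal R\ \text{fixed by }L}\eps_\rho\,E_{L,t-i}(r_\rho)\qquad\text{for all }L\le G_u .
\end{equation}
These are finitely many congruence conditions on $n$ (Lemma~\ref{basic}), and each can be tested by solving linear equations over $\Z$. When $G=1$ they say that $|n|$ is admissible.

\begin{theorem}\label{main}
Fix $\eta>0$ and a finite partial Steiner system $P$ with parameters $t,k$ on which $G$ acts. Let $X\supseteq P$ be a $G$-set of sufficiently large size $v$, and let $f(H)$ be the number of points of $X$ fixed by $H\le G$. Assume that
\begin{equation}\label{growth}
f(H)^{|H:K|-1/(20t)}\le f(K)\le f(H)^{|H:K|-\eta}\qquad\text{whenever }K<H\le G .
\end{equation}
Then the following are equivalent.
\begin{itemize}
\item[\rm(i)] There is a $G$-invariant $S(t,k,v)$ on $X$.
\item[\rm(ii)] The profile of $X$ is divisible.
\item[\rm(iii)] There is an $S(t,k,v)$ on $X$ that contains the blocks of $P$ and has full automorphism group $G$.
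\end{itemize}
\end{theorem}

Condition \eqref{growth} costs nothing when we are free to choose the action outside $P$. Call $v$ \emph{$G$-admissible} if $v=|n|$ for some divisible profile $n$, possibly with negative values. These integers form a computable union of congruence classes.

\begin{theorem}\label{orders}
Let $P$ be as above. If $v$ is $G$-admissible and sufficiently large, then $P$ embeds equivariantly in an $S(t,k,v)$ with full automorphism group $G$. Conversely, if $P$ has at least $t-1$ point-orbits of each type and embeds equivariantly in a $G$-invariant $S(t,k,v)$, then $v$ is $G$-admissible.
\end{theorem}

The conditions can be solved explicitly in many cases.

\begin{theorem}\label{explicit}
In each of the following cases an admissible integer $v$ is $G$-admissible. Hence, if $v$ is large enough, $G\cong\Aut D$ for some $S(t,k,v)$ $D$.
\begin{itemize}
\item[\rm(a)] No prime less than $t$ divides $|G|$.
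\item[\rm(b)] No prime $\le t/2$ divides $|G|$, and $k\ge\lfloor (t+1)^2/4\rfloor$.
\item[\rm(c)] $G$ is arbitrary, $k\ge\lfloor (t+1)^2/4\rfloor$, and $v\equiv k$ modulo $t!\prod_{j=1}^t\binom{k-t+j}{j}$.
\end{itemize}
\end{theorem}

For $t\le3$, parts (a) and (b) cover every group, every $k$ and every large admissible $v$. In particular, Babai's conjecture holds. For $t\ge4$ neither restriction on the primes can be weakened, and the one in (b) is needed for arbitrarily large $k$:

\begin{theorem}\label{sharp}
Let $q\ge\max(t,p^3)$ be a power of a prime $p$, and let $v\equiv t-1\pmod q$. Infinitely many such $v$ are admissible. No $S(t,k,v)$ has an automorphism of order $q$ if either
\begin{itemize}
\item[\rm(a)] $2<p<t$ and $k=t+1$, or
\item[\rm(b)] $p\le t/2$ and $k\equiv t-2\pmod q$.
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{main} covers the $t$-sets in order of decreasing stabilizer. Those with stabilizer $H$ pose a design problem in which the points are $H$-orbits, weighted by their lengths. We cut this problem into ordinary clique decompositions on the fixed points of $H$, and these are supplied by Glock, K\"uhn, Lo and Osthus \cite{GKLO}. The difficulty is that each decomposition changes the divisibility conditions for the later ones. We control this with one integral solution, having coefficients in Burnside rings, together with switches placed in advance that keep the construction congruent to it.

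Section~\ref{Divisibility} produces the integral solution, and Section~\ref{Examples} proves Theorems~\ref{explicit} and~\ref{sharp}. Sections~\ref{Weighted} and~\ref{GKLOsection} prepare the construction of Section~\ref{Induction}. Unwanted automorphisms are removed in Section~\ref{Final}.

\medskip
\noindent\emph{Preliminaries}: Put
\[
d:=k-t,\qquad N_0:=\prod_{j=0}^t\binom{d+j}{j},\qquad N:=N_0^{t+1}.
\]
Let $*$ be the fixed point of $Y$, and let $\delta$ be its characteristic function. The profile of a subset of $X_r$ records its number of points over each $y\in Y$.

All linear combinations have integer coefficients. Disjoint union is written as a product and extended linearly. If $x$ is a combination of sets, $x(I)$ is the sum of the coefficients of the sets containing $I$.

We use the Chernoff--Hoeffding bounds, including this adapted form. If a process makes contributions in $[0,C]$ whose conditional expectations always have sum at most $\mu/2$, then the total exceeds $\mu$ with probability at most $e^{-\mu/6C}$. Except in Section~\ref{Final}, there will be polynomially many totals to control, with permitted deviations at least a fixed positive power of $v$. A union bound therefore applies.

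\section{Divisibility}\label{Divisibility}

The first lemma comes from the theory of signed designs of Graver--Jurkat \cite{GJ} and Wilson \cite{Wi1}, in the form due to Frankl \cite{Fr} and Bier \cite{Bi}. Call $J=\{j_1<\dots<j_i\}\subseteq\{1,\dots,n\}$ \emph{standard} if $j_h\ge2h$ for all $h$. Then the $h$th smallest number $j_h'$ outside $J$ is less than $j_h$. Put $\omega_J:=\prod_h(j_h-j_h')$.

\begin{lemma}\label{basis}
Let $n\ge2r$. For each standard $J$ with $|J|\le r$, choose an $(r-|J|)$-set $D_J$ avoiding all $j_h,j_h'$. Then the $\omega_JD_J$ form a $\Z$-basis for the combinations $x$ of $r$-subsets of $\{1,\dots,n\}$. Moreover, the numbers $x(I)$, for standard $I$ with $|I|\le r$, form a system of $\Z$-coordinates.
\end{lemma}

\begin{proof}
By the ballot theorem there are $\binom nr$ such sets $J$. We have $(\omega_JD_J)(I)=0$ unless $I$ meets every pair $\{j_h,j_h'\}$. In the latter case $|I|>|J|$, or $|I|=|J|$ and $I$ has smaller sum than $J$, or $I=J$; and $(\omega_JD_J)(J)=1$. Thus the two square integer matrices in question have unitriangular product.
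\end{proof}

For a finite $G$-set $\Omega$, let $A(G,\Omega)$ be the free abelian group on the conjugacy classes $[H,\omega]$ of pairs with $\omega\in\Omega$ and $H\le G_\omega$. A finite $G$-set $\mathcal R$ with an equivariant map $\pi$ to $\Omega$ gives the element $\sum[G_\rho,\pi(\rho)]$, summed over orbit representatives. Its \emph{$L$-mark} is $\sum\pi(\rho)$, summed over the $\rho$ fixed by $L\le G$. Marks extend linearly. Since $A(G,\Omega)$ is a direct sum of Burnside rings of stabilizers, two standard facts apply \cite[Chapter~1]{tD}:
\begin{itemize}
\item[(B1)] An element is determined by its marks.
\item[(B2)] Suppose we are given, for each $L$, a combination of $L$-fixed points of $\Omega$. If this family is compatible with conjugation and divisible by $|G|$, then it is the family of marks of an element.
\end{itemize}

Let $\Pi_s$ be the set of profiles $r\ge0$ with $|r|=s$. Its $L$-fixed members may be identified with the monomials of degree $s$ in the $x_O$. If $r\ge0$ is $H$-invariant, the $s$-subsets of $X_r$ give an element $e_s(r)\in A(H,\Pi_s)$ with marks $E_{L,s}(r)$. Such an element also exists when $r$ has negative values: add a large multiple of $s!\,|G|$ to $r$ and use (B2).

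Define $\partial\colon A(G,\binom Xk)\to A(G,\binom Xt)$ by $\partial[H,B]:=\sum[H_T,T]$, summed over representatives $T$ of the $H$-orbits on the $t$-subsets of $B$. Define $\partial\colon A(H,\Pi_{s+d})\to A(H,\Pi_s)$ in the same way, using the profiles of the $s$-subsets of $X_r$. By (B1), condition \eqref{div} says that
\[
e_{t-i}(n-u)\in\partial A(G_u,\Pi_{k-i}).
\]

\begin{lemma}\label{basic}
{\rm(i)} If $n\ge t-1$ everywhere and $X_n$ carries a $G$-invariant $S(t,k,|n|)$, then $n$ is divisible.

{\rm(ii)} For $s\le t$, the cokernel of $\partial\colon A(H,\Pi_{s+d})\to A(H,\Pi_s)$ is killed by $N_0$. Hence the divisibility of $n$ depends only on $n$ modulo $M:=t!\,|G|N_0$.
\end{lemma}

\begin{proof}
(i) Let $\mathcal R$ be the set of blocks $B\supseteq X_u$, each with sign $+1$ and the profile of $B-X_u$. Every $L$-invariant $t$-set containing $X_u$ lies in a unique block, and this block is $L$-invariant. This gives \eqref{div}.

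(ii) For $r\in\Pi_s$, the element $\partial[K,r+d\delta]$ is $\binom{r(*)+d}{d}[K,r]$ plus terms whose profiles are larger at $*$. Use descending induction on $r(*)$. Changing $n$ modulo $M$ changes the marks of $e_s(n-u)$ by multiples of $|G|N_0$. By (B1) and (B2), it changes $e_s(n-u)$ by a multiple of $N_0$.
\end{proof}

Let $\mathbf 1\in A(G,\binom Xt)$ be the element given by the $G$-set of all $t$-subsets of $X$. A $G$-invariant Steiner system gives a solution of $\partial x=\mathbf 1$. This equation refines the Kramer--Mesner equations \cite{KM} by recording stabilizers.

\begin{proposition}\label{integral}
If $X=X_n$, where $n$ is divisible and $n\ge2k$ everywhere, then $\mathbf 1\in\partial A(G,\binom Xk)$.
\end{proposition}

\begin{proof}
Call $I\subseteq X$ standard if it is standard in each fiber over $Y$. This notion is $G$-invariant. For $j\in\{t,k\}$, let $\Omega_j$ be the set of pairs $(I,r)$ with $I$ standard and $r\in\Pi_{j-|I|}$. Replace each $j$-set $W$ by the set of all pairs $(I,\text{profile of }W-I)$ with $I\subseteq W$ standard. This defines a map
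\[
\beta_j\colon A\bigl(G,\tbinom Xj\bigr)\longrightarrow A(G,\Omega_j)=\bigoplus_I A(G_I,\Pi_{j-|I|}),
\]
where $I$ runs through orbit representatives of the standard sets of size at most $j$.

\emph{The map $\beta_j$ is an isomorphism.} An $H$-invariant subset of $X$ amounts to a subset of $\{1,\dots,n(O)\}$ for each $H$-orbit $O$ on $Y$. So on $H$-marks $\beta_j$ is a direct sum of tensor products of the coordinate maps in Lemma~\ref{basis}, and is invertible over $\Z$. Now $\beta_j$ sends symbols $[H,\cdot]$ to combinations of symbols $[K,\cdot]$ with $K\le H$, so it is block triangular. The diagonal block for $H$ is obtained from the map on $H$-marks by taking $N_G(H)$-coinvariants, and hence is invertible.

In these coordinates $\partial$ acts on each summand separately. It is zero if $|I|>t$, and otherwise is the map in Lemma~\ref{basic}(ii), which is onto when $|I|=t$. If $|I|<t$ and $I$ has profile $u$, then the $I$-component of $\beta_t\mathbf 1$ is the restriction of $e_{t-|I|}(n-u)$ to $G_I\le G_u$. This lies in the image of $\partial$ because $n$ is divisible.
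\end{proof}

\section{Theorems~\ref{explicit} and~\ref{sharp}}\label{Examples}

\begin{proof}[Proof of Theorem~\ref{explicit}]
We show that $n=v\delta$ is divisible. The assertion about $\Aut D$ then follows from Theorem~\ref{orders}. Fix $u$, and write $i=|u|$, $s=t-i$ and $H=G_u$. Let $u_0=u-u(*)\delta$, with support $S$. In cases (b) and (c) we have
\begin{equation}\label{room}
k-i\ge is,
\end{equation}
since $i(s+1)\le\lfloor(t+1)^2/4\rfloor$.

(c) Put $r_b=(k-i)\delta+b(u_0-|u_0|\delta)$. These profiles are $H$-invariant, $r_{-1}=k\delta-u$, and $r_0,\dots,r_s\in\Pi_{k-i}$ by \eqref{room}. The coefficients of $E_{L,s}(r_b)$ are polynomials in $b$ of degree at most $s$. Therefore
\[
e_s(k\delta-u)=\sum_{b=0}^s(-1)^b\binom{s+1}{b+1}e_s(r_b),
\]
which settles $v=k$. In general $e_s(v\delta-u)=\sum_j\binom{v-k}{j}z^je_{s-j}(k\delta-u)$, where multiplication by $z=x_*$ means adding $\delta$ to profiles. The terms with $j\ge1$ are multiples of $N_0$, so Lemma~\ref{basic}(ii) applies.

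(a) Here $H$ fixes $S$ pointwise. We use only profiles supported on $S\cup\{*\}$, with trivial action on $\mathcal R$, so it is enough to consider $L=1$. Put $\zeta_y=x_y-z$ for $y\in S$. Since $1+x_y=(1+z)+\zeta_y$, in multi-index notation on $S$ we have
\begin{equation}\label{expand}
E_{1,s}(r)=\sum_{|\alpha|\le s}\binom r\alpha\binom{|r|-|\alpha|}{s-|\alpha|}\zeta^\alpha z^{s-|\alpha|}.
\end{equation}
Take finite differences in $r|_S$ at $0$, keeping $|r|=k-i$. This shows that each
\[
F_\alpha:=\binom{k-i-|\alpha|}{s-|\alpha|}\zeta^\alpha z^{s-|\alpha|}
\]
is a combination of the $E_{1,s}(r)$ with $r\in\Pi_{k-i}$. So is $E_{1,s}(v\delta-u)=\sum_\alpha\binom{-u}{\alpha}\lambda_{i+|\alpha|}F_\alpha$.

(b) By the preceding argument we may assume that $H$ moves a point of $S$. A nontrivial orbit on $S$ has length less than $t$, so its length is a prime $p>t/2$. Thus there is just one such orbit $O$, with $u=1$ on $O$, and $s<p$. The group induced on $O$ has order $p$. Otherwise, by primitivity, a point stabilizer would move all the other $p-1$ points and so have an orbit of length $p-1$. That would force $p=3$ and $2>t/2$, contrary to $p<t$.

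Let $K$ be the kernel of this action. It will act trivially on $\mathcal R$, so only the $K$-mark and the $H$-mark matter. Write $\alpha=(\beta,\gamma)$, with $\beta$ supported on $S-O$ and $\gamma$ on $O$. Fix $\beta$, and put
\[
s'=s-|\beta|,\qquad k'=k-i-|\beta|,\qquad v'=v-i-|\beta|,\qquad \lambda=\lambda_{i+|\beta|}.
\]
For $0\le b\le s'$, take the $\beta$th finite difference of the profiles in $\Pi_{k-i}$ that equal $b$ on $O$. The profiles needed are nonnegative by \eqref{room}. As $x_O$ has degree greater than $s$, we obtain an element of the image of $\partial$ with
\[
H\text{-mark }\binom{k'-pb}{s'}\zeta^\beta z^{s'}\qquad\text{and}\qquad K\text{-mark }\sum_\gamma\binom b\gamma F_{\beta,\gamma}.
\]

We claim that there are integers $c_0,\dots,c_{s'}$ such that
\[
\sum_b c_b\binom{k'-pb}{s'}=\binom{v'+p}{s'},\qquad \sum_bc_b\equiv\lambda\pmod p .
\]
The choice $(\lambda,0,\dots,0)$ gives $\binom{v'}{s'}$, which is correct modulo $p$, and exactly correct if $s'=0$. If $s'\ge1$, consider the ideal of $\Z$ formed by the left sides with $p\mid\sum c_b$. It contains $p^{s'}$, by taking an $s'$th difference. It also contains $p\binom{k'}{s'}$ and $\binom{k'}{s'}-\binom{k'-p}{s'}$. One of these is not divisible by $p^2$, because $\binom x{s'}$ has simple roots modulo $p$. So the ideal contains $p$, which proves the claim.

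Subtract these elements from $e_s(v\delta-u)$, with coefficients $\binom{-u}{\beta}c_b$, for all $\beta$ and $b$. By \eqref{expand}, the remainder has $H$-mark $0$. Its $K$-mark is an $H$-invariant combination of the $F_{\beta,\gamma}$ in which each $F_{\beta,0}$ has coefficient divisible by $p$. Since $H/K$ permutes the $\gamma$ with $0<|\gamma|<p$ semiregularly, this mark is $\sum_{g\in H/K}F^g$ for some combination $F$ of the $F_\alpha$. Regular $H/K$-orbits in $\mathcal R$ therefore supply the remainder.
\end{proof}

\begin{remark}
For a fixed group, a bound on $k$ that is linear in $t$ suffices. If $k\ge(t-1)|Y|$, there is a $G$-invariant $n\ge t-1$ with $|n|=k$, and it satisfies \eqref{div} with $|\mathcal R|=1$. Hence every $v\equiv k\pmod M$ is $G$-admissible.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Every $v\equiv t-1\pmod{q\cdot k!}$ is admissible. Suppose that an automorphism $g$ has order $q$, and let $h=g^{q/p}$ have $f$ fixed points and $m>0$ cycles of length $p$. Then $q$ divides $v-f=pm$, so $f\ge t-1$ and $p\mid m$.

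(a) The blocks on an $h$-invariant $(t-1)$-set pair off the fixed points outside it. Apply this to $t-1$ fixed points, and then to one cycle together with $t-1-p$ fixed points. Both $f-t+1$ and $f-t+1+p$ must be even, which is impossible.

(b) Take the derived design at one cycle together with $t-2p$ fixed points. It is an $S(p,k',v')$ with $k'\equiv p-2$ and $v'\equiv p-1\pmod{p^3}$, on which $h$ has $m'=m-1$ cycles of length $p$. Let $b_B$ be the number of these in a fixed block $B$. Counting the two kinds of invariant $p$-sets gives
\[
\sum_Bb_B=m',\qquad\sum_B\binom{k'-pb_B}{p}=\binom{v'-pm'}{p}.
\]
Modulo $p^2$, and up to a common sign, the second equation is $\sum_B\binom{pb_B+1}{p}\equiv\binom{pm'}{p}$. Now
\[
\binom{pb}{p}=b\prod_{j=1}^{p-1}\frac{pb-j}{j}\equiv b,\qquad
\binom{pb+1}{p}=\frac{pb+1}{pb+1-p}\binom{pb}{p}\equiv(1+p)b\pmod{p^2}.
\]
Thus $p\mid m'$, contrary to $p\mid m$.
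\end{proof}

\section{Weighted sets}\label{Weighted}

There is no group in this section. A \emph{weighted set} $V$ is a finite set of vertices divided into classes $V_c$, indexed by a fixed finite set. The vertices of $V_c$ have a positive integer weight $w(c)$, and $V_0$ is the only class of weight $1$. The weight $w(U)$ of a subset is the sum of the weights of its vertices, and its \emph{type} is $(|U\cap V_c|)_c$. \emph{Embeddings} are injections that preserve classes.

An \emph{edge} is a subset of weight $t$, and its \emph{height} is the number of its vertices in $V_0$. A \emph{block} is a subset of weight $k$. A \emph{packing} is a family of subsets any two of which meet in weight less than $t$.

\subsection{Null combinations}
Let $\partial$ send each block to the sum of its edges. Write $x_\tau$ for the part of type $\tau$ of a combination $x$. If $I$ has type $(i_c)$, then
\begin{equation}\label{links}
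(\partial x)_\sigma(I)=\sum_\tau x_\tau(I)\prod_c\binom{\tau_c-i_c}{\sigma_c-i_c}.
\end{equation}
Call $x$ \emph{null} if $x_\tau(I)=0$ for all $\tau$ whenever $w(I)<t$, and \emph{$N$-null} if this holds modulo $N$. Both properties are preserved by $\partial$.

An \emph{octahedron} of weight $w(U)$ is a product $\omega=\prod_{u\in U}(u-u')$, where $u'$ is in the class of $u$ and all these vertices are distinct. If $w(U)\ge t$, then any product $\omega D$ is null. If $w(U)=t$ and $w(D)=d$, then $\partial(\omega D)=\omega$.

For $0\le a\le t+1$, let $Z_a(V)$ be the group of combinations $x$ of blocks such that $\partial x$ involves no edge of height less than $a$. Let $Q_0$ be a weighted set with $3k$ vertices in each class.

\begin{lemma}\label{null}
Suppose that $|V_c|\ge3k$ for all $c$.
\begin{itemize}
\item[\rm(i)] A null combination $x$ of blocks or edges is a combination of products $\omega D$ with $\omega$ of weight at least $t$. If also $x_\tau(I)=0$ for all $\tau$ and all edges $I$, these weights can be taken greater than $t$. An $N$-null combination is congruent modulo $N$ to a null one.
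\item[\rm(ii)] Every $N$-null combination of edges is $\partial x$ for some $x$. If it is null, then $x$ can be chosen null.
\item[\rm(iii)] $Z_a(V)$ is spanned by the images of $Z_a(Q_0)$ under embeddings.
\end{itemize}
\end{lemma}

\begin{proof}
Order each class, and call a set standard if it is standard in each class. For each type, take tensor products of the bases and coordinates in Lemma~\ref{basis}.

(i) By triangularity, the coefficient of $\omega_JD_J$ in $x_\tau$ is a combination of numbers $x_\tau(I)$ with $w(I)\le w(J)$.

(ii) The second assertion follows from (i). For the first, it remains to show that $Ne$ is in the image for each edge $e$. Let $A=e\cap V_0$ have size $a$. Consider the map that sends each $(a+d)$-subset of $V_0$ to the sum of its $a$-subsets. In standard coordinates it is diagonal, with entries $\binom{d+j}{j}$. So $N_0A$ is the image of some $x$, and $\partial((e-A)x)$ is $N_0e$ plus edges of greater height. Use descending induction on height.

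(iii) The $x_\tau(I)$ with $I$ standard are free coordinates. By \eqref{links}, membership in $Z_a(V)$ imposes conditions on each $I$ separately. So $Z_a(V)$ is spanned by elements $x$ whose coordinates vanish except at a single $I$. Let $V'$ consist of $I$ and the first $2k$ vertices of each class. A subset of $V'$ of size at most $k$ is standard in $V'$ exactly when it is standard in $V$. Hence some combination on $V'$ has the same coordinates as $x$, and so equals $x$.
\end{proof}

\subsection{Switches}
Let $Q$ be a weighted set with $w(Q)\ge t$, and let $F$ be a product of finite fields, each of size at least $w(Q)$. Assign $w(y)$ elements of $F$ to each $y\in Q$, so that the differences of all $w(Q)$ assigned elements are units. Put
\[
Q^*:=\{(y,\alpha)\mid y\in Q,\ \alpha\in F^{w(y)}\},
\]
with $(y,\alpha)$ in the class of $y$. Evaluating a polynomial $\pi$ at the assigned elements gives an embedding $\iota_\pi\colon Q\to Q^*$. Let $\Upsilon^+$ be the family of images $\iota_\pi(Q)$ with $\deg\pi<t$, and let $\Upsilon^-$ be the family with $\pi$ monic of degree $t$.

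By interpolation, a set of weight $j\le t$ that projects injectively to $Q$ lies in exactly $|F|^{t-j}$ members of each family. Both families are packings, and members of different families meet in weight at most $t$. In particular, if $Q$ is a block, then $\Upsilon^+-\Upsilon^-$ is null, has a single type, and is killed by $\partial$. We then call $(\Upsilon^+,\Upsilon^-)$ a \emph{trade}.

The next proof adapts Keevash's splitting and elimination of cliques \cite{Ke1,Ke2}.

\begin{lemma}\label{switch}
For each $z\in Z_a(Q_0)$ there are a weighted set $Q_z\supseteq Q_0$ and packings $P_z^+,P_z^-$ of blocks of $Q_z$ such that $P_z^+-P_z^-\in Z_a(Q_z)$ and $z-(P_z^+-P_z^-)$ is null.
\end{lemma}

\begin{proof}
We modify $z$ by null combinations, adding vertices as needed and staying in $Z_a$.

Suppose that an edge $e$ of $Q_0$ occurs in some $\partial z_\tau$. Let $\omega=\prod_{u\in e}(u-u')$ with new vertices $u'$. If $e$ has positive coefficient in $\partial z_\tau$ and negative coefficient in $\partial z_{\tau'}$, subtract $\omega(D-D')$, where $D,D'$ are new and $eD,eD'$ have types $\tau,\tau'$. If only one sign occurs, then $e$ has height at least $a$, and we subtract $\omega D$ with that sign. Repeat until no edge of $Q_0$ occurs. Then:
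\begin{itemize}
\item[$(\dagger)$] For every edge, its positive coefficients in the $\partial z_\tau$ have sum at most $1$, and its negative coefficients have sum at least $-1$.
\end{itemize}
From now on we only add or subtract trades, so $(\dagger)$ persists.

View $z$ as a list of signed blocks. To \emph{split} a positive member $B$, take a trade with $B\in\Upsilon^+$ and all its other vertices new. Replace $B$ by positive members $\Upsilon^-$ and negative members $\Upsilon^+-\{B\}$. Split negative members with the signs reversed. Each old edge remains in the same number of members of each sign, and each new edge is in at most one of each sign. Split every member once. Any two members now meet in weight at most $t$, and further splitting preserves this.

Suppose that an edge $e$ lies in two members of the same sign. By $(\dagger)$ it lies in a positive member $B$ and a negative member $B^-$ of the same type, and $B\cap B^-=e$. Split $B$, and let $B^+$ be the new positive member containing $e$. The vertices of $B^+-e$ are new. Thus every other member meets $B^+\cup B^-$ inside $B^+$ or inside $B^-$.

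Take a trade with $B^+\in\Upsilon^+$, with $B^-$ the member of $\Upsilon^-$ containing $e$, and with all other vertices new. Subtract $\Upsilon^+-\Upsilon^-$, cancelling $B^+$ and $B^-$. By the preceding paragraph, members still meet in weight at most $t$. The edge $e$ loses one member of each sign. The other edges of $B^\pm$ keep their numbers. Every other edge of the trade was in no member, and is now in one of each sign.

Hence the process ends. At that point the members of each sign form a packing.
\end{proof}

\subsection{Sites}
Call two combinations of embeddings $Q\to V$ \emph{congruent} if their restrictions to each $U\subseteq Q$ with $w(U)<t$ agree modulo $N$. Applied to any combination of subsets of $Q$, they then give results whose difference is $N$-null.

The next lemma provides places for the switches. Its role is similar to that of the degree-shifting devices in \cite{GKLO}.

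\begin{lemma}\label{sites}
Let $Q_1,\dots,Q_b$ be weighted sets of weight at least $t$. There is an integer $h$ such that the following holds for each $\xi>0$ and all large $m$. Suppose that $m^{w(c)-1/(10t)}\le|V_c|\le m^{w(c)}$ for all $c$. Let $\mathcal K$ be a family of subsets of $V$ containing all those of weight less than $t$, and assume:
\begin{itemize}
\item[\rm(E)] For each $c$ and each $S\subseteq V$ with $|S|\le h$, at least $\xi|V_c|$ vertices $u\in V_c-S$ satisfy $U\cup\{u\}\in\mathcal K$ for all $U\subseteq S$ with $U\in\mathcal K$.
\end{itemize}
Then there are sets $\Phi_j$ of embeddings $Q_j\to V$ such that
\begin{itemize}
\item[\rm(i)] the images of all these embeddings lie in $\mathcal K$ and together form a packing;
\item[\rm(ii)] each $S$ with $w(S)<t$ lies in at most $m^{t-w(S)-1/3}$ images; and
\item[\rm(iii)] each combination of embeddings of $Q_j$ is congruent to the sum of a subset of $\Phi_j$.
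\end{itemize}
\end{lemma}

\begin{proof}
\emph{A spanning list.} Fix $Q=Q_j$. Partition each $V_c$ that is needed into nearly equal parts $W_y$, one for each $y\in Q$ of class $c$. By choosing at random, we find $O(\log m)$ such partitions so that each embedding belongs to $\prod_yW_y$ for one of them.

For each partition, order the parts, and write $u^-$ for the predecessor of $u$. For $U\subseteq Q$ and each choice of non-initial vertices $u_y\in W_y$ $(y\in U)$, form the tensor
\[
\bigotimes_{y\in U}(u_y-u_y^-)\otimes\bigotimes_{y\notin U}b_y .
\]
Here the $b_y\in W_y$ are chosen uniformly and independently, afresh for each tensor. If every $b_y$ were the initial vertex of $W_y$, these tensors would form a basis of $\Z[\prod_yW_y]$. Our choice changes that basis unitriangularly with respect to inclusion of the sets $U$, so we still have a basis. The tensors with $w(U)\ge t$ are congruent to $0$. Hence the list $\Psi$ of embeddings occurring in the remaining tensors spans, up to congruence.

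Let $w(U')<t$. The expected number of members of $\Psi$ with a given restriction to $U'$ is at most
\[
O(\log m)\max_{w(U)<t} m^{w(U-U')}m^{-w(U'-U)+1/10}=O\bigl(m^{t-w(U')-9/10}\log m\bigr).
\]
By Chernoff's bound we may assume that all these numbers are at most $m^{t-w(U')-3/4}$.

\emph{Making a packing.} Form $Q^*$ using a ring $F$ with $N\mid|F|$, and let $h=\max_j|Q_j^*|$. The sum of the $\iota_\pi$ with $\deg\pi<t$ is congruent to $0$. For each $j$ and each $\psi$ in the list for $Q_j$, do the following $N$ times. Choose an embedding $\psi^*\colon Q_j^*\to V$ with $\psi^*\iota_0=\psi$, and put into $\Phi_j$ all $\psi^*\iota_\pi$ with $\pi\ne0$ and $\deg\pi<t$. Each batch has sum congruent to $-\psi$, which gives (iii).

We choose $\psi^*$ one vertex at a time. Let $S$ be the part of its image already chosen. Pick the next vertex $u\in V_c$ uniformly among those provided by (E), excluding any $u$ for which a set $U\cup\{u\}$ of weight at least $t$, with $U\subseteq S$, lies in an image from an earlier batch. While (i) and (ii) hold, this excludes $O(m^{w(c)-1/3})=o(|V_c|)$ vertices: use (i) if $w(U)\ge t$, and (ii) otherwise. So there are at least $\xi|V_c|/2$ choices. Each new image meets $\psi(Q_j)$ in weight less than $t$, so (i) is maintained.

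To check (ii), fix $S$ of weight less than $t$, and split it as $S_1\cup S_2$, with $S_1$ in the image of $\psi$ and $S_2$ newly chosen. The conditional expectations of the numbers of new images containing $S$ have sum at most
\[
\sum_{S_1}O\bigl(m^{t-w(S_1)-3/4}\,m^{-w(S_2)+1/10}\bigr)=o\bigl(m^{t-w(S)-1/3}\bigr).
\]
Each batch contributes $O(1)$. So with high probability (ii) never fails.
\end{proof}

\section{Glock, K\"uhn, Lo and Osthus}\label{GKLOsection}

A \emph{complex} $\mathcal C$ is a family of sets closed under taking subsets. The \emph{link} of $b\in\mathcal C$ consists of the sets $e$ disjoint from $b$ with $b\cup e\in\mathcal C$, on the vertices outside $b$. Say that a complex on $m$ vertices is \emph{$(\eps,\xi,\kappa,a)$-good} if
\begin{itemize}
\item for some $\theta\ge\xi$, each of its $a$-sets lies in $(\theta\pm\eps)m^{\kappa-a}$ of its $\kappa$-sets;
\item each of its $a$-sets lies in at least $\xi m^\kappa$ of its $(\kappa+a)$-sets; and
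\item each set $e$ of $a$ vertices lies in at least $\xi m^{\kappa-a}$ sets of size $\kappa$ whose $a$-subsets other than $e$ all belong to the complex.
\end{itemize}
A family of $a$-sets is \emph{$\kappa$-divisible} if, for $i<a$, the number of its members containing any given $i$-set is a multiple of $\binom{\kappa-i}{a-i}$. We need the following special case of the decomposition theorem for supercomplexes.

\begin{theorem}[{\cite[Theorem~4.7]{GKLO}}]\label{GKLO}
Given $\kappa>a\ge1$ and $\xi>0$, there is $\eps>0$ such that the following holds for every complex $\mathcal C$ on sufficiently many vertices. Suppose that, for $0\le i\le a$, the intersection of the links of any nonempty family of at most $2^i$ $i$-sets of $\mathcal C$ is $(\eps,\xi,\kappa-i,a-i)$-good. If the family of $a$-sets of $\mathcal C$ is $\kappa$-divisible, then some family of $\kappa$-sets of $\mathcal C$ covers each of them exactly once.
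\end{theorem}

We will apply this theorem many times on the same vertex set, so we need decompositions that can be chosen at random with small overlaps. For $a\le j\le\kappa$, let $\Gamma_j$ be a family of $j$-subsets of an $m$-set. Call $(\Gamma_j)$ \emph{$\eps$-typical} with densities $p_j$ if, for every family $\mathcal S$ of at most $8^\kappa$ sets $S$ with $a\le|S|+1\le\kappa$, there are
\[
\Bigl(\prod_{S\in\mathcal S}p_{|S|+1}\pm\eps\Bigr)m
\]
vertices $u$ with $S\cup\{u\}\in\Gamma_{|S|+1}$ for all $S\in\mathcal S$. A \emph{clique} is a $\kappa$-set whose $j$-subsets lie in $\Gamma_j$ for $a\le j\le\kappa$. A \emph{decomposition} is a family of cliques covering each member of $\Gamma_a$ exactly once.

\begin{lemma}\label{spread}
Given $\kappa>a\ge0$ and $\xi>0$, there are $\eps>0$ and $C$ such that the following holds for large $m$. Suppose that $(\Gamma_j)$ is $\eps$-typical with densities at least $\xi$, and that $\Gamma_a$ is $\kappa$-divisible. Then there is a random decomposition in which each set $J$ with $|J|\ge a$ is covered with probability at most $Cm^{a-|J|}$.
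\end{lemma}

\begin{proof}
We first show that a decomposition exists if $(\Gamma_j)$ is $\eps_0$-typical, for a suitable $\eps_0$. If $a=0$ we need at most one clique, and it can be chosen greedily. If $a\ge1$, let $\mathcal C$ consist of the sets whose $j$-subsets lie in $\Gamma_j$ for $a\le j\le\kappa$. In a common link as in Theorem~\ref{GKLO}, count each of the three kinds of extension by adding one vertex at a time. The condition on the next vertex is given by a family $\mathcal S$ as above. The number of members of $\mathcal S$ of each size does not depend on the initial set or on the earlier choices. So each count is $\theta\pm O(\eps_0)$ times the appropriate power of $m$, where $\theta$ is a product of boundedly many densities and is independent of the initial set. Thus Theorem~\ref{GKLO} applies.

Put $\eps=\eps_0/(8^\kappa+1)$. Give weights $g(J)\ge0$, with sum $1$, to the sets $J$ with $a\le|J|\le\kappa$. By the minimax theorem, it suffices to find for each such $g$ a decomposition with
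\[
\sum_{J\text{ covered}}g(J)\,m^{|J|-a}\le C .
\]
Let $W(S)=\sum_{J\supseteq S}g(J)$, so that $\sum_{u\notin S}W(S\cup\{u\})\le\kappa W(S)$. For $j>a$, delete from $\Gamma_j$ every $S$ such that
\[
W(S)>\frac{\kappa}{\eps m}\max_{u\in S}W(S-\{u\}).
\]
Each $(j-1)$-set lies in at most $\eps m$ deleted $j$-sets. What remains is $\eps_0$-typical, and so has a decomposition. If this covers $J$, then removing one vertex at a time gives an $a$-set $A\subseteq J$ with $g(J)\le W(J)\le(\kappa/\eps m)^{|J|-a}W(A)$. Each $A$ lies in at most one clique of the decomposition, and $\sum_AW(A)\le2^\kappa$. Hence we may take $C=(4\kappa/\eps)^\kappa$.
\end{proof}

\section{One subgroup at a time}\label{Induction}

In this section $X=X_n$ satisfies \eqref{growth} and $v$ is large. Then $f(H)\ge v^{1/|G|}$ for all $H$, and $f(K)\ge f(H)^{3/2}$ if $K<H$. So all but $o(f(K))$ of the points fixed by $K$ have stabilizer exactly $K$, and there are $\Theta(f(K))$ orbits of $G$ with point stabilizer $K$.

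For $H\le G$, let $V=V(H)$ be the set of $H$-orbits on $X$ of length at most $k$. Weight them by length, and divide them into classes by isomorphism type. We identify a subset of $V$ with its union. Thus edges and blocks are the $H$-invariant $t$-sets and $k$-sets, and $V_0$ is the set of fixed points of $H$. With $m=f(H)=|V_0|$, we have
\begin{equation}\label{classes}
m^{w(c)-1/(10t)}\le|V_c|\le m^{w(c)-\eta}\qquad(c\ne0).
\end{equation}
Extend the notation $[H,\cdot]$ linearly. For a combination $x$ of blocks of $V$, the element $\partial[H,x]$ is $[H,\partial x]$ plus symbols belonging to proper subgroups of $H$.

The next lemma tells us how closely we must follow an integral solution in order to leave a solvable problem for the smaller subgroups.

\begin{lemma}\label{descent}
Let $\Lambda$ be the span of all $\partial[K,B]$ with $K<H$. If $x$ is an $N$-null combination of blocks of $V(H)$ and $\partial x=0$, then $\partial[H,x]\in\Lambda$.
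\end{lemma}

\begin{proof}
First, $N[K,T]\in\Lambda$ for all $K<H$ and all $K$-invariant $t$-sets $T$. This is proved as in Lemma~\ref{null}(ii), using the fixed points of $G$ in place of $V_0$. That argument shows that, modulo $\Lambda$, the element $N_0[K,T]$ is a combination of symbols $[K',T']$, where $K'\le K$ and $T'$ has more $G$-fixed points than $T$.

Next consider a combination $\omega D$ of blocks. The octahedron $\omega$ comes from disjoint $H$-invariant sets $U,U'\subseteq X$ and an $H$-isomorphism $U\to U'$, denoted by a prime. There is an element $\chi\in A(H,\binom Xk)$ whose $L$-mark is
\[
\prod_O(O-O')\cdot D\qquad(O\text{ running through the $L$-orbits on }U).
\]
To see this, take the $H$-set of functions $U\to\{0,\dots,|H|-1\}$. Send each function to the union of $D$, its zero set, and the primed copy of its support. The marks are $\prod_O(O+(|H|-1)O')\cdot D$, so (B2) applies.

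The $H$-mark shows that $\chi-[H,\omega D]$ involves only proper subgroups of $H$. The $L$-mark of $\partial\chi$ is $0$ if $|U|>t$, and is $\prod_O(O-O')$ if $|U|=t$. By (B1), after passing from $H$ to $G$, we obtain:
\begin{itemize}
\item if $\omega$ has weight greater than $t$, then $\partial[H,\omega D]\in\Lambda$;
\item if $\omega$ has weight $t$, then $\partial[H,\omega D]$ is independent of $D$ modulo $\Lambda$.
\end{itemize}

Suppose that $x$ is null, and expand it by Lemma~\ref{null}(i). We may discard the terms of weight greater than $t$, and assume in the others that $D\subseteq V_0$. Then $x=\sum c_j\omega_jD_j$ with $\sum c_j\omega_j=\partial x=0$, and the type of $\omega_j$ determines that of $\omega_jD_j$. It follows that $x_\tau(I)=0$ for all $\tau$ and all edges $I$. By Lemma~\ref{null}(i) again, $\partial[H,x]\in\Lambda$.

In general, write $x=x_0+Nx_1$ with $x_0$ null. Then $\partial x_1=-\partial x_0/N$ is null, so $\partial x_1=\partial x_2$ for some null $x_2$. The preceding paragraph applies to $x_0+Nx_2$. Since $\partial[H,x_1-x_2]$ involves only proper subgroups of $H$, the first paragraph deals with $N(x_1-x_2)$.
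\end{proof}

Call a family of $t$-subsets of $X$ \emph{$\eps$-sparse} if the following holds for each $S\subseteq X$ with $|S|<t$ and each type of $G$-orbit. At most a proportion $\eps$ of the orbits $O$ of that type are disjoint from $S$ and have a subset $Z$ with $S\cup Z$ in the family.

\begin{proposition}\label{completion}
There is $\eps>0$ such that the following holds for large $v$. Suppose that $X$ satisfies \eqref{growth} and has divisible profile. Then every $G$-invariant partial Steiner system on $X$ whose covered $t$-sets are $\eps$-sparse is contained in a $G$-invariant $S(t,k,v)$.
\end{proposition}

\begin{proof}
Let $H_1,\dots,H_\ell$ represent the conjugacy classes of subgroups of $G$, in order of nonincreasing size. Let $\Lambda_j$ be the span of the $\partial[H_i,B]$ with $i\ge j$, so $\Lambda_{\ell+1}=0$. For a $G$-invariant partial system $\mathcal P$, let $J(\mathcal P)\in A(G,\binom Xt)$ be given by the uncovered $t$-sets. Thus $J(\mathcal P)=\mathbf 1-\sum\partial[G_B,B]$, summed over orbit representatives of the blocks. Call $\mathcal P$ \emph{$(j,\eps)$-ready} if
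\begin{itemize}
\item $J(\mathcal P)\in\Lambda_j$, and
\item the covered $t$-sets whose stabilizers are conjugate to some $H_i$ with $i\ge j$ form an $\eps$-sparse family.
\end{itemize}
The given system is $(1,\eps)$-ready by Proposition~\ref{integral}, and a system that is ready for $j=\ell+1$ is complete. So it suffices to prove the following, and then to choose the constants for $j=\ell,\dots,1$ in turn.

\smallskip
\emph{For each $\eps'>0$ there is $\eps>0$ such that every $(j,\eps)$-ready $\mathcal P$ extends to a $(j+1,\eps')$-ready system.}
\smallskip

Put $H=H_j$ and $V=V(H)$. Choose $\rho\le1/|G|$ sufficiently small in terms of $\eps'$, and then $\eps$ sufficiently small in terms of $\rho$. The argument has five steps.

\smallskip\noindent(I) \emph{Allowed $t$-sets.}
Make an independent random choice in each $G$-orbit of $t$-sets, as follows.
\begin{itemize}
\item If it has members with stabilizer $H$, \emph{select} one of these uniformly.
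\item If it has members whose stabilizers are proper subgroups of $H$, select at most one $H$-orbit of such members, each with probability $\rho$.
\end{itemize}
By Chernoff's bound, with high probability the $G$-orbits of the second kind in which something is selected form an $O(\rho)$-sparse family. Call a $t$-set \emph{allowed} if it is selected and is not covered by $\mathcal P$. Let $\mathcal K$ be the family of subsets of $V$ for which all $t$-subsets of the union are allowed.

The $G$-images of any packing of blocks in $\mathcal K$ can be added to $\mathcal P$. Indeed, suppose that a $t$-set $T$ satisfies $T\subseteq B$ and $T^g\subseteq B'$ for members $B,B'$ of the packing. Both $t$-sets are selected, so $g\in G_TH=H$, and then $B=B'$. This also shows that $G_B=H$. The sparseness required for $(j+1,\eps')$-readiness will hold automatically.

Fix $S\subseteq V$ of bounded size. Call a vertex $u$ \emph{fresh} if the $G$-stabilizers of its points lie in $H$ and its $G$-orbit misses $S$. Suppose that $T,T^g\subseteq S\cup u$ are $t$-sets meeting $u$. Then $g$ sends a point of $u$ into $u$, so $g\in H$. Hence these $t$-sets have stabilizers in $H$, and their $H$-orbits are selected independently. The probability is $1/|N_G(H):H|$ for an $H$-invariant $t$-set, and $\rho$ otherwise. Fresh vertices in different $G$-orbits involve disjoint sets of choices. Also, by sparseness, for all but $O(\eps)|V_c|$ of the fresh $u\in V_c$ none of these $t$-sets is covered by $\mathcal P$. Chernoff's bound therefore lets us fix a selection with two further properties.

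First, $\mathcal K$ satisfies condition (E) of Lemma~\ref{sites}, for the constant $h$ needed in (II) and some $\xi=\xi(\rho)>0$.

Second, let $0\le a\le t$, and let $T_0\subseteq V-V_0$ have weight $t-a$. For $a\le i\le a+d$, let $\Gamma_i(T_0)$ consist of the $i$-sets $A\subseteq V_0$ such that every $t$-set $T$ with $A\subseteq T\subseteq T_0\cup A$ is allowed. Then
\begin{equation}\label{typical}
(\Gamma_i(T_0))_i\ \text{ is $O(\eps)$-typical, with densities at least }\xi .
\end{equation}
Here the density $p_i$ is the product of the selection probabilities above, one for each $H$-orbit of sets of $t-i$ points of $T_0$. We have also used that all but $o(m)$ vertices of $V_0$ are fresh.

\smallskip\noindent(II) \emph{Sites.}
For each $a=0,\dots,t+1$, fix a finite generating set of $Z_a(Q_0)$. For each generator $z$, fix $Q_z$ and $P_z^\pm$ as in Lemma~\ref{switch}, treating generators for different $a$ as distinct. Apply Lemma~\ref{sites} to the list consisting of all the $Q_z$ and, for each $g\in N_G(H)$, one edge of each type. This list, and hence $h$, depends only on $t$, $k$ and $G$.

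Call the resulting images \emph{sites}, and write $\Phi_z$ for the set of chosen embeddings of $Q_z$. Each set of weight $t-1$ lies in at most $m^{2/3}$ sites.

\smallskip\noindent(III) \emph{Representatives.}
Let $R$ be the sum of the allowed edges. They represent the $G$-orbits of uncovered $t$-sets with stabilizer conjugate to $H$. Since $\mathcal P$ is ready,
\begin{equation}\label{leave}
J(\mathcal P)\in\partial[H,x]+\Lambda_{j+1}
\end{equation}
for some combination $x$ of blocks. No symbol $[H,\cdot]$ occurs in $\Lambda_{j+1}$, so $[H,R]=[H,\partial x]$. That is,
\[
R-\partial x=\sum_{g\in N_G(H)}(s_g-s_g^{\,g})
\]
for some combinations $s_g$ of edges.

By Lemma~\ref{sites}(iii), there is a set $S_g$ of the edge sites belonging to $g$ such that $s_g-S_g$ is $N$-null. By Lemma~\ref{null}(ii), $s_g-S_g=\partial x_g$ for some $x_g$. For each $T\in S_g$, select $T^g$ instead of $T$. Replace $x$ by $x+\sum_g(x_g-x_g^{\,g})$. This does not change $[H,x]$, and we now have
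\[
R=\partial x .
\]
The sites for the $Q_z$ are still in $\mathcal K$, because the sites form a packing. Each set of weight $t-1$ lies in only $O(m^{2/3})$ edges whose status has changed, so \eqref{typical} still holds.

\smallskip\noindent(IV) \emph{Covering $R$.}
We construct a packing $y$ of blocks in $\mathcal K$ such that $\partial y=R$ and $x-y$ is $N$-null. Begin with the union of all the $\phi(P_z^-)$, $\phi\in\Phi_z$. We carry out stages $a=0,\dots,t+1$. At the start of stage $a$, the packing $y$ will cover every allowed edge of height less than $a$.

Apart from blocks of the switches, stage $a$ adds only \emph{cell blocks} $T_0\cup A$, where $T_0\subseteq V-V_0$ has weight $t-a$ and $A\subseteq V_0$. The edges of such a block that contain $T_0$ are \emph{principal}, and have height $a$. Its other edges are \emph{incidental}, and have greater height. No incidental edge will lie in a site. Since the vertices of $A$ have weight $1$, any set that meets a cell block in weight at least $t$ shares an edge with it.

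\emph{Switching.} At the start of stage $a$ we have $x-y\in Z_a(V)$. By Lemma~\ref{null}(iii), $x-y$ is a combination of images of the generators $z$ for $a$ under embeddings of the $Q_z$. By Lemmas~\ref{sites}(iii) and~\ref{switch}, we can make $x-y$ $N$-null by replacing $\phi(P_z^-)$ with $\phi(P_z^+)$ for suitable $\phi\in\Phi_z$, where $z$ runs through these generators.

This does not change which edges of height less than $a$ are covered. Also $y$ remains a packing. For if a block of $\phi(P_z^+)$ shared an edge with an earlier cell block, this edge would be principal. It would have height less than $a$, and so would already have been covered by $\phi(P_z^-)$. If $a=t+1$ we are finished.

\emph{Cells.} If $a\le t$, consider in turn each $T_0\subseteq V-V_0$ of weight $t-a$. From $\Gamma_a(T_0)$ delete those $A$ for which $T_0\cup A$ is already covered by $y$. For $i>a$, delete from $\Gamma_i(T_0)$ those $A$ for which some edge $Z\cup A$, with $Z\subseteq T_0$, is already covered by $y$ or lies in a site. Take a random decomposition of what remains, as in Lemma~\ref{spread} with $\kappa=a+d$. Add $T_0\cup A$ to $y$ for each of its cliques $A$. Then $y$ is still a packing in $\mathcal K$, and it covers all allowed edges of height $a$ containing $T_0$. We must check the two hypotheses of that lemma.

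For divisibility, note that $R-\partial y=\partial(x-y)$ is $N$-null just after the switching. Let $I\subseteq V_0$ with $|I|<a$. The number of remaining members of $\Gamma_a(T_0)$ containing $I$ is $(R-\partial y)_\sigma(T_0\cup I)$, where $\sigma$ is the type of the principal edges. It is therefore divisible by $N$. The other cells of stage $a$ do not affect this number.

For typicality, the sites are harmless by (II), and the principal edges of other cells cause no further deletions. So by \eqref{typical} it suffices to show that each set $S$ of weight $t-1$ lies in only $o(m)$ incidental edges. Write $S=Z\cup I$ with $I=S\cap V_0$. A cell $T_0$ of stage $a$ can contribute only if $Z\subsetneq T_0$, in which case $|I|\ge a$. It then contributes at most $k$, and only if one of its cliques contains $I$. The conditional probability of this is at most $Cm^{a-|I|}$. By \eqref{classes}, the number of such $T_0$ is
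\[
O\bigl(m^{t-a-w(Z)-\eta}\bigr)=O\bigl(m^{|I|+1-a-\eta}\bigr).
\]
The conditional expectations thus have sum $O(m^{1-\eta})$, where we may assume $\eta<1$. Stop the process if any of these counts exceeds $m^{1-\eta/2}$. Until then Lemma~\ref{spread} applies, and by the adapted Chernoff bound the process is, with high probability, never stopped.

\smallskip\noindent(V) \emph{The new remainder.}
Add the $G$-images of $y$ to $\mathcal P$. By (I) and \eqref{leave}, the new remainder is
\[
J(\mathcal P)-\partial[H,y]\in\partial[H,x-y]+\Lambda_{j+1}.
\]
Since $x-y$ is $N$-null and $\partial(x-y)=0$, Lemma~\ref{descent} shows that it lies in $\Lambda_{j+1}$.
\end{proof}

\section{Theorems~\ref{main} and~\ref{orders}}\label{Final}

We remove unwanted automorphisms by counting, in the spirit of Babai's proof that almost all Steiner triple systems are asymmetric \cite{Ba2}. There is no need to recover an underlying geometry as in \cite{Ka1}.

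\begin{lemma}\label{fixed}
For large $v$, a nontrivial automorphism $\sigma$ of an $S(t,k,v)$ fixes at most $3v/5$ points.
\end{lemma}

\begin{proof}
We may take the derived design at $t-2$ fixed points. Let $x$ be a moved point. A block on $x$ that has two fixed points is fixed, and so is the block through $x$ and $x^\sigma$. Hence there are at most $v/(d+1)+k+t$ fixed points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (iii) implies (i), and (i) implies (ii) by Lemma~\ref{basic}(i). Assume (ii). Almost all points of $X$ lie in regular orbits, and in particular $G$ is faithful.

Take a trade $(\Upsilon^+,\Upsilon^-)$ on a set $W$ all of whose weights are $1$, and fix $B\in\Upsilon^+$. Choose $r=\lceil v^{11/10}\rceil$ maps $\phi_i\colon W\to X$ uniformly and independently. Call $\sigma\in\Sym(X)$ \emph{far} if, for each $g\in G$, the proportion $p_g$ of points at which $\sigma$ and $g$ agree is at most $3/5$. Say that $i$ \emph{detects} $\sigma$ if $\phi_i(B)^\sigma$ is not contained in any $\phi_i(W)^g$.

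For far $\sigma$, the probability that $i$ does not detect $\sigma$ is at most $\sum_gp_g^k+O(1/v)$. This is at most $3/5+o(1)$, since $\sum_gp_g\le1+o(1)$. As $v!=e^{o(r)}$, with high probability every far $\sigma$ is detected by at least $r/3$ indices.

Discard $i$ unless the $|W|$ values of $\phi_i$ lie in distinct regular orbits outside $P$, and no other $\phi_j(W)$ meets two of these orbits. With high probability only $o(r)$ indices are discarded, and each orbit meets at most $v^{1/5}$ of the images. Fix such a choice. Any two of the remaining sets $\phi_i(W)^g$ share at most one point. So $P$ and all the $\phi_i(\Upsilon^+)^g$ form a $G$-invariant partial Steiner system, and its covered $t$-sets are $o(1)$-sparse. Complete it by Proposition~\ref{completion}.

Now toss a fair coin for each remaining $i$, to decide whether to replace all the $\phi_i(\Upsilon^+)^g$ by the $\phi_i(\Upsilon^-)^g$. The result $D$ is a $G$-invariant $S(t,k,v)$ containing $P$. By Lemma~\ref{fixed}, each $\sigma\in\Aut D-G$ is far.

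Fix a far $\sigma$, and let $i$ detect it. The $i$th coin decides whether $\phi_i(B)$ is a block. Whether $\phi_i(B)^\sigma$ is a block depends on at most one coin, which is not the $i$th. So the condition $\sigma\in\Aut D$ either prescribes the $i$th coin or ties it to another one. At least $r/4$ indices remain that detect $\sigma$, so this condition has probability at most $2^{-r/8}$. Since $v!\,2^{-r/8}<1$, some outcome has $\Aut D=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orders}]
The converse is Lemma~\ref{basic}(i). For the first assertion, choose $\gamma<1$ and $\eta>0$ such that
\[
w-1/(20t)<w^\gamma<w-\eta\qquad(2\le w\le|G|).
\]
Let $n_0$ be divisible with $|n_0|=v$. On each nonregular orbit of $Y$, choose the constant value
\[
n(y)=v^{|G_y|^{-\gamma}}+O(1),\qquad n(y)\equiv n_0(y)\pmod{M|G|}.
\]
Choose the value on the regular orbit so that $|n|=v$. Then $n\equiv n_0\pmod M$, so $n$ is divisible by Lemma~\ref{basic}(ii). On $X_n$ we have $f(H)=\Theta(v^{|H|^{-\gamma}})$. Hence, for large $v$, the set $X_n$ satisfies \eqref{growth} and contains a copy of $P$. Apply Theorem~\ref{main}.
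\end{proof}

\section{Problems}

\begin{remark}
The range in \eqref{growth} is narrow, and we do not know the largest range in which Theorem~\ref{main} holds. Polynomial inequalities between numbers of fixed points can be forced. For example, let $t=p$ be prime, let an automorphism of order $p$ fix $f$ points, and suppose that $d+1$ does not divide $f-p+1$. Then every set of $p-1$ fixed points lies in a block containing a $p$-cycle. Each cycle lies in only one block, so $f^{p-1}=O(v)$.
\end{remark}

\begin{remark}
The converse in Theorem~\ref{orders} requires orbits of every type. An action that omits some types is subject to fewer conditions, so $G$ might act faithfully on an $S(t,k,v)$ although $v$ is not $G$-admissible. Such actions are not classified here. We also do not know whether the bound $\lfloor(t+1)^2/4\rfloor$ can be replaced by one linear in $t$ if only some $G$-admissible $v$ is wanted for each $G$.
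\end{remark}

\begin{remark}
Kantor \cite[Section~8]{Ka2} proposed reaching full automorphism groups through a conjecture about two affine spaces on one set. Our argument bypasses that conjecture and does not decide it. Our designs also have $v$ very large compared with $k$, so they give no information on which groups act on finite projective planes.
\end{remark}

\end{document}
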